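# The Complex Horseshoe Locus: Bounded Components

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

Our subject is the parameter space of the Hénon family
$$f_{a,b}(x,y)=(y,\;y^2-a-bx),\qquad b\ne0,$$
acting on $\mathbf C^2$. As $b\to0$ this family degenerates to the quadratic polynomials $y^2-a$, and one would like to know which features of the one-dimensional parameter space survive when $b\neq0$.

Let $K$ be the set of points with bounded orbits. We call $f$ a *horseshoe* if $K$ is a hyperbolic set and $f|K$ is topologically conjugate to the full 2-shift. The set $\mathcal H$ of such parameters $(a,b)$ is the *complex horseshoe locus*. Its one-dimensional counterpart, the shift locus, is connected in every degree (see [DP]). In degree two it is the complement of the Mandelbrot set.

For real horseshoes the analogy with dimension one has held up well. Examples were given by Devaney and Nitecki [DN]. Bedford and Smillie [BS1] showed that a real map of maximal entropy can fail to be hyperbolic only by having a quadratic tangency. For each sign of $b$, the real horseshoes form a connected region bounded by one curve of tangencies, which issues from the Ulam–von Neumann parameter $(2,0)$. This was proved for small $b$ in [BS2], and for all $b$, with computer assistance, by Arai and Ishii [AI].

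Less is known about $\mathcal H$. By work of Hubbard and Oberste-Vorth (see [O]) it contains the region $|a|>2(1+|b|)^2$. Arai [A] proved that the component containing this region has infinite monodromy group, and Lipa [L] has proposed a description of this monodromy. Bedford and Smillie [BS3] raised the question of whether this component is all of $\mathcal H$, and thought it likely. The question is repeated in [AI, §1.3] and in the problem list [X]. We show that the answer is no.

**Theorem 1.** *The complex horseshoe locus has infinitely many connected components. There is a sequence of components, each relatively compact in $\mathbf C\times\mathbf C^*$, which converges to $(2,0)$.*

The new components are enclosed by attracting and neutral cycles. Let us say that a periodic point is *non-expanding* if its multipliers have modulus at most 1. A horseshoe has no such point, so Theorem 1 is a consequence of the following.

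**Theorem 2.** *There is a constant $\kappa>0$ and, for infinitely many $m$, an open set $V_m$ of parameters such that:*

1. *On $V_m$ we have $a=2+O(2^{-m})$ and $b=i\kappa2^{-m}(1+o(1))$.*
2. *Every map in $\partial V_m$ has a non-expanding periodic point.*
3. *$V_m$ contains a horseshoe.*

Thus there are infinitely many hyperbolic Hénon maps, all conjugate on their Julia sets, no two of which can be joined by a path of hyperbolic maps.

The mechanism is as follows. Suppose that a cycle has multiplier $-1+\eta$, with $\eta$ small. Then this cycle or its double is attracting, unless $\eta$ lies near the imaginary axis. A path of horseshoes therefore cannot take $\eta$ through the origin from one half of that axis to the other. If three cycles are in this situation, the three numbers $\eta_i$ depend on only two parameters. In our case they satisfy, approximately, $\eta_1+\eta_2+\eta_3=\mathrm{const}$. Three points of a ray with a prescribed sum range over a bounded set.

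We obtain the three cycles from a return map which converges to a family of quartic polynomials. Compositions of two quadratic polynomials occur in the "swallows" of Milnor [M], and were obtained as limits in the Hénon family by Berger [B]. Such a composition has only two critical values. We take one of the two transitions so long that the Jacobian leaves a linear term in the limit, and this creates a third critical value. Related ways of producing polynomials of higher degree from quadratic tangencies go back to [GST].

Most of the work consists in showing that the whole of $K$, and not only the part seen by the return map, is a horseshoe. We use markers in the sense of Hedlund [H]. Codings near the Ulam–von Neumann map were used in [BS2, BS3], and our test for hyperbolicity is the one used in [A]. No computer calculation is involved. Hubbard's conjecture on the monodromy group (see [BS3]) concerns the unbounded component and is not addressed here.

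## §1. Background

An orbit of $f$ is a sequence $x=(x_n)_{n\in\mathbf Z}$ with
$$x_{n+1}=x_n^2-a-bx_{n-1}.\tag{1.1}$$
We identify $K$ with the set of bounded solutions. For $(a,b)$ near $(2,0)$ these satisfy $|x_n|\le3$. The difference of two solutions $x,x'$ satisfies
$$\xi_{n+1}=s_n\xi_n-b\xi_{n-1},\qquad s_n=x_n+x_n'.\tag{1.2}$$
When $x=x'$, this is the equation for tangent vectors.

We use two known results. First, $f^n$ has $2^n$ fixed points, counted with multiplicity [FM]. Second, a compact invariant set on which $f$ is chain recurrent is hyperbolic if no nonzero tangent vector over it has a bounded full orbit ([CFS], [SS]; see [A, §3]).

**Proposition 1.1.** *Let $h:K\to\{+,-\}^{\mathbf Z}$ be continuous and commute with the shift. Suppose that (1.2) has no nonzero bounded solution whenever $h(x)=h(x')$. Then $f$ is a horseshoe.*

**Proof.** Taking $\xi=x-x'$ shows that $h$ is injective. Taking $x=x'$ shows that the fixed points of $f^n$ are simple, so there are $2^n$ of them. Thus $h(K)$ contains all periodic sequences, and $h$ is a conjugacy. In particular $f|K$ is chain recurrent, and hence hyperbolic. $\square$

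From §3 on, $m$ will be a large multiple of 4, and
$$\varepsilon=\kappa2^{-m},\qquad \alpha\kappa^2=\pi^2\left(\tfrac19-\tfrac1{16}\right),\qquad \alpha=\sqrt{1-1/\sqrt2}.$$
The letters $C,c$ denote positive constants independent of $m$, and $P$ denotes a fixed power of $m$. They may change from line to line. We write $A\asymp B$ if $c\le|A/B|\le C$, and $A\approx B$ if $A=B(1+O(\varepsilon^c))$. We say that $A$ is *nearly real* if $A\approx\pm|A|$. Factors $P$ are absorbed by $\varepsilon^c$, and the relation $\approx$ is preserved under products of $O(m^2)$ factors.

Suppose that $b\asymp\varepsilon$ and $|s_n|\le6$. An interval of integers $(i,j)$ is *good* if $|s_n|$ and $|s_ns_{n+1}|$ are at least $c\varepsilon^{3/4}$ for indices in it. Define $D$ by
$$D(i,i)=0,\quad D(i,i+1)=1,\quad D(i,n+1)=s_nD(i,n)-bD(i,n-1).$$
Since $D$ is a tridiagonal determinant, we also have $D(n-1,j)=s_nD(n,j)-bD(n+1,j)$.

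**Lemma 1.2.** *On a good interval, the ratios $D(i,n+1)/D(i,n)$ and $D(n-1,j)/D(n,j)$ are $s_n(1+O(\varepsilon^{1/4}))$. Solutions of (1.2) satisfy*
$$\xi_n=\frac{b^{n-i}D(n,j)\,\xi_i+D(i,n)\,\xi_j}{D(i,j)},\qquad i\le n\le j.\tag{1.3}$$
*If $(-k,0)$ and $(0,j)$ are good, then*
$$p\,\xi_0=\frac{\xi_j}{D(0,j)}+\frac{b^k\xi_{-k}}{D(-k,0)},\qquad p=s_0-\frac{bD(1,j)}{D(0,j)}-\frac{bD(-k,-1)}{D(-k,0)}.\tag{1.4}$$

**Proof.** The first assertion follows by induction from the recurrences. The two functions $D(i,n)$ and $b^{n-i}D(n,j)$ solve (1.2), which gives (1.3). Substitution in (1.2) at $n=0$ gives (1.4). $\square$

We call $p$ the *pivot*. Its second term is the continued fraction $E=b/(s_1-b/(s_2-\cdots))$, and its third term is similar. Suppose that $E,\tilde E$ are formed from $s,\tilde s$ on good intervals containing $(0,j)$, and that $|s_1\cdots s_n|,|\tilde s_1\cdots\tilde s_n|\ge c$ for $n<j$. Then
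$$|E-\tilde E|\le\sum_{0<n<j}(C\varepsilon)^n|s_n-\tilde s_n|+(C\varepsilon)^{j-1}.\tag{1.5}$$
Indeed, the tails $E_n\approx b/s_n$ satisfy $E_n-\tilde E_n=b^{-1}E_n\tilde E_n(\tilde s_n-s_n+E_{n+1}-\tilde E_{n+1})$.

## §2. A Family of Quartic Polynomials

For $\rho\in\mathbf C$ and $\tau\in\mathbf C^2$ we put
$$W=X(X+\tau_1),\qquad Q_{\rho,\tau}(X)=W(W+\tau_2)+\rho X,\qquad F_{\rho,\tau}(Z,X)=(W,Q_{\rho,\tau}(X)).$$
Let $\Delta=\{|Z|,|X|<2\}$. The nonzero fixed points of $Q_{\rho,0}=X^4+\rho X$ are the cube roots $X_1,X_2,X_3$ of $1-\rho$. They have multiplier $4-3\rho$, which is $-1$ when $\rho=5/3$. A holomorphic map $F$ close to $F_{5/3,0}$ on $\Delta$ thus has three fixed points, each with one multiplier near $0$ and one of the form $-1+\eta_i$.

**Lemma 2.1.** *If $F$ is sufficiently close to $F_{5/3,0}$, and $|\mathrm{Im}\,\eta_i|\le|\mathrm{Re}\,\eta_i|$ for some $i$, then $F$ has a non-expanding periodic point.*

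**Proof.** Write $\eta=\eta_i$. If $\mathrm{Re}\,\eta\ge0$, the fixed point is non-expanding. Otherwise, diagonalize the linear part and remove the nonresonant terms in $z^2$. This gives
$$F(z,t)=\big((-1+\eta)z+\chi z^3+O(z^4,zt,t^2),\ \lambda t+O(z^3,zt,t^2)\big),$$
with $\lambda$ small. For $F_{5/3,0}$ we have $\chi=(6X_i^2)^2+4X_i=-20X_i$, so $\chi$ stays away from zero. Hence $F^2$ has a fixed point with $t=O(z^3)$ and $z^2=-\eta/\chi+o(\eta)$. One of its multipliers is small, and the other is $1+4\eta+o(\eta)$. It is therefore attracting. $\square$

**Proposition 2.2.** *There is $t_1>0$ with the following property. Let $|\rho-5/3|<t_1$ and $\mathrm{Im}\,\rho>0$. Let $F^m_\tau$ be holomorphic on $\Delta\times\{|\tau|<1\}$ and converge uniformly to $F_{\rho,\tau}$. Then for large $m$ there is an open set $U_m\Subset\{|\tau|<1\}$ such that $F^m_\tau$ has a non-expanding periodic point for every $\tau\in\partial U_m$. The sets $U_m$ contain a fixed neighborhood of $0$.*

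**Proof.** Since $Q_{\rho,\tau}=X^4+2\tau_1X^3+\tau_2X^2+\rho X+O(|\tau|^2)$, the multipliers of $F^m_\tau$ satisfy
$$\eta_i=5-3\rho-2\tau_1X_i^2-2\tau_2X_i+O(|\tau|^2)+o(1).$$
The three linear terms have sum zero and vanish together only at $\tau=0$. We may thus choose a small $t_0$, and then $t_1$, so that for large $m$
$$\Big|\sum\eta_i\Big|<\tfrac12\sum|\eta_i|\qquad\text{on }|\tau|=t_0.$$
Let $U_m=\{|\tau|<t_0:\mathrm{Im}\,\eta_i<0\text{ for }i=1,2,3\}$. This set contains a fixed neighborhood of $0$.

Suppose that Lemma 2.1 does not apply at some $\tau\in\partial U_m$. Then $-\mathrm{Im}\,\eta_i>|\mathrm{Re}\,\eta_i|$ for all $i$. It follows that $|\tau|=t_0$ and $|\sum\eta_i|\ge\sum|\eta_i|/\sqrt2$, a contradiction. $\square$

**Lemma 2.3.** *There is a number $\rho$ with $|\rho-5/3|<t_1$, whose argument is $\varphi=\pi/4^\nu$ for an integer $\nu\ge3$, such that all critical points of $X^4+\rho X$ escape.*

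**Proof.** By symmetry the three critical points escape together. The set $\mathcal E$ of $\rho$ for which they do so is open, is invariant under conjugation, and contains all large $\rho$. It is connected by the maximum principle. Its closure contains $5/3$, for otherwise the family would be stable near $5/3$, and the neutral fixed points would persist [MSS].

For $\rho\in\mathcal E$ all cycles are repelling. By Lemma 2.1, near $5/3$ the set $\mathcal E$ lies in $\{|\mathrm{Im}\,\rho|>|\mathrm{Re}\,\rho-5/3|\}$. So there are paths in $\mathcal E$, in the upper half of this cone, which go from points arbitrarily close to $5/3$ out to a small fixed circle. Along these paths $\arg\rho$ takes every sufficiently small positive value. $\square$

We fix $\rho$ and $\varphi$ for the rest of the paper.

## §3. Orbits near the Ulam–von Neumann Map

For $(z,a,b)$ near $(0,2,0)$, the implicit function theorem gives a unique sequence $(z,g(z),\dots)$, uniformly near $(z,-2,2,2,\dots)$, which solves (1.1) for $n\ge1$. It is holomorphic in $(z,a,b)$, and $g(z)-g(0)=O(bz)$. Put
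$$\mu=a+g(0)-\sqrt2\,b.$$
At $(2,0)$ we have $\mu=0$ and $\partial\mu/\partial a=2/3$, so $(\mu,b)$ are local coordinates. In this section we assume
$$b\approx i\varepsilon,\qquad \mu=O(\varepsilon^2).\tag{3.1}$$
In particular $a=2+O(\varepsilon)$, and $x_{n+1}=x_n^2-2+O(\varepsilon)$ on $K$.

**Lemma 3.1.** *If $x\in K$, each $x_n$ is within $C\sqrt\varepsilon$ of $[-2,2]$. Write $2\cos\theta_n$, $0\le\theta_n\le\pi$, for the nearest point. Let $x'$ belong to $K$, or be an orbit of $x^2-2$ in $[-2,2]$. If $\mathrm{Re}\,x_l$ and $\mathrm{Re}\,x'_l$ have the same sign for $n\le l<j$, then*
$$|\theta_n-\theta_n'|\le2^{n-j}|\theta_j-\theta'_j|+C\varepsilon^{1/4}.$$

**Proof.** The Green function $G$ of $[-2,2]$ is Hölder of exponent $1/2$ and satisfies $G(x^2-2)=2G(x)$. Thus $2\sup G(x_n)\le\sup G(x_n)+C\sqrt\varepsilon$, which gives the first assertion. It follows that $\theta_{l+1}=\min(2\theta_l,2\pi-2\theta_l)+O(\varepsilon^{1/4})$, which gives the second. $\square$

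Fix a small $c_0>0$, and call a time $n$ a *passage* if $|x_n|<c_0$. Suppose that $0$ is a passage. Then $x_{-1}=\pm\sqrt2+O(|x_0|+\varepsilon)$. With $Y=x_1-g(x_0)$, equation (1.1) becomes
$$x_0^2=Y+(\sqrt2\pm\sqrt2)\,b+O(\varepsilon^2+\varepsilon|x_0|).\tag{3.2}$$
Let $q\ge2$ be the first index with $\mathrm{Re}\,x_q\le0$, allowing $q=\infty$. If we compare $x$ with $(x_0,g(x_0),\dots)$ by means of (1.3), we get
$$Y=\xi_q/D(0,q),\tag{3.3}$$
with $Y=0$ if $q=\infty$. Here $\xi_q$ and $s_1$ are nearly real and negative. The other $s_n$ are nearly real and positive, and equal $4+O(2^{n-q}+\varepsilon^{1/4})$. Hence $Y\approx|Y|\asymp4^{-q}$ if $q\le3m$, and $Y=O(\varepsilon^2)$ otherwise.

The passage is a *marker* if $\mathrm{Re}\,x_{-1}<0$ and $q>3m/4$. All times other than markers are *regular*. The *symbol* of a marker is $*$, and the symbol of a regular time $n$ is the sign of $\mathrm{Re}\,x_n$.

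**Lemma 3.2.** *Each symbol is a locally constant function on $K$. For $x,x'\in K$:*

1. *At a marker, $|x_n|\le C\varepsilon^{3/4}$.*
2. *At a regular time, $|x_n|\ge c\varepsilon^{3/4}$. If the preceding symbol is $+$, then $|x_n|\ge c\sqrt\varepsilon$, and one of $\pm x_n$ has argument within $O(\varepsilon^c)$ of $[0,\pi/4]$. Otherwise $x_n$ is nearly real.*
3. *Let $n$ be regular. If $x,x'$ have the same symbols from time $n-1$ through a later marker, or forever, then $x_n\approx x_n'$.*
4. *If $x,x'$ are regular with equal signs on $(i,j)$, then $(i,j)$ is good for $s=x+x'$, and*
$$\prod_{i<n<j}|s_n|\ge c\,\varepsilon^{3/4}(1.7)^{j-i}.$$
*The factor $\varepsilon^{3/4}$ may be omitted if $j$ is a marker for both.*

**Proof.** Assertions 1 and 2 follow from (3.2) at passages, and from Lemma 3.1 elsewhere. They keep the real parts which define the symbols away from zero, so the symbols are locally constant.

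In 3, Lemma 3.1 gives $x_l-x_l'=O(\varepsilon^{1/4})$ from time $n$ up to the marker. This suffices unless $n$ is a passage. In that case (3.3) shows that $Y\approx Y'$ or that both are $O(\varepsilon^2)$, and we apply (3.2).

For 4, call $n$ central if $|x_n|\le3/2$, and put $t_n=|4-x_n^2|^{1/2}$. We claim that for consecutive central times $n<n'$, with $n$ regular,
$$\prod_{n\le l<n'}|2x_l|\ge(1.9)^{n'-n}\,t_{n'}/t_n.$$
If $n'-n$ is large, then $n$ is a passage with $q=n'-n+O(1)$, and $|x_n|\ge c2^{-q}$ by (3.2). All but boundedly many of the other factors exceed $3.9$, and the claim follows. If $n'-n$ is bounded, it follows from $4-x_{l+1}^2=x_l^2(4-x_l^2)+O(\varepsilon)$.

At noncentral times $|2x_l|\ge3$. Thus the inequalities in 4 hold for $\prod|2x_n|$, with $1.9$ in place of $1.7$. By 2 we have $|s_n|\ge0.9(|x_n|+|x'_n|)$, and we use the arithmetic–geometric mean inequality. The interval is good because two consecutive $x_n$ cannot both be small. $\square$

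**Lemma 3.3.** *Replace the stars in the symbol sequence of $x$ by arbitrary signs. The markers are then exactly the positions of $?$ in the occurrences of the pattern $-\,?\,-\,(+)^{3m/4-1}$.*

**Proof.** The pattern occurs at each marker, and its specified positions are regular. Conversely, in any occurrence, none of the specified positions is both preceded by $-$ and followed by $-+$. So these positions are regular. By Lemma 3.1 the position of $?$ is a passage, and hence a marker. $\square$

## §4. A Periodic Orbit and its Return Map

The *model* of a word in $+,-$ is the real orbit segment $\hat x$ of $x^2-2$ which has these signs and whose next point is $0$. If the word has length $k$ and the model starts at $2\cos\theta$, then
$$\prod|2\hat x_n|=2^k/\sin\theta.\tag{4.1}$$
We will use three words. The model of the $i$-th starts at $-2+Y_i$.

- The first is $L_1=-\,(+)^m(-)^{m/2-2}+-$. Here $Y_1\approx(\pi/3)^24^{-m}$.
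- The second is $-\,(+)^m$. Here $Y_2\approx(\pi/4)^24^{-m}$, so $Y_1-Y_2\approx\alpha\varepsilon^2$.
- The third is $\omega\,(-)^{n_0}$, with $n_0\ge2m$. The word $\omega$ has length $m/2+\lceil4\log_2m\rceil$. Its cylinder contains $-2+2\sqrt2\,\varepsilon\cot2\varphi$, or is adjacent to one that does. Thus $Y_3=2\sqrt2\,\varepsilon\cot(2\varphi)(1+O(m^{-4}))$.

The model points outside $\omega$ have modulus greater than $0.55$. Those in $\omega$ have modulus at least $cm^{-4}$: the first $m/2-C$ are near $\pm2$, and the rest reach a point near $-1$ within $4\log_2m+C$ steps.

We join the second and third words by a minus sign, placed at position $\ell=m+2$:
$$L_2=-\,(+)^m-\omega\,(-)^{n_0}.$$
As the model value at position $\ell$ we take
$$\hat z=-\sqrt{Y_3+2\sqrt2\,i\varepsilon},\qquad \arg(-\hat z)=\varphi+O(m^{-4}).$$
Let $N_i-1$ be the length of $L_i$, and let $\Lambda_i=\prod2\hat x_n$ over $L_i$. Then $N_1=3m/2+2$ is even and $\Lambda_1$ is real. Put
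$$\gamma=(i\varepsilon)^{N_1}/\Lambda_1\in\mathbf R,\qquad \rho_m=-\gamma\Lambda_2.$$

**Lemma 4.1.** *For a sequence of values of $m$ we can choose $\omega$ and $n_0\asymp m^2$ so that $\rho_m\to\rho$ and $\arg\rho_m=\varphi+O(m^{-4})$.*

**Proof.** By (4.1), $|\rho_m|=(C_\varphi+o(1))\,\kappa^{N_1}2^{n_0-e(m)}$, where $C_\varphi>0$ and $e(m)\asymp m^2$ is a positive integer. Since $\kappa$ is transcendental, $\log_2\kappa$ is irrational. So $m$ and $n_0$ can be chosen to make $|\rho_m|\to|\rho|$. Adjacent cylinders give opposite signs to $\Lambda_2$, and we choose $\omega$ to give the required argument. $\square$

We restrict to these $m$. Choose $r_1,r_2\neq0$ with $r_2=\Lambda_1r_1^2$ and $r_1=\Lambda_2r_2^2$. Then
$$\Lambda_1\asymp\varepsilon^{-5/2},\qquad r_1^2\asymp\varepsilon^{m+19/3},\qquad r_2\asymp\varepsilon^{m+23/6}.\tag{4.2}$$

**Proposition 4.2.** *There are parameters $(a,b)=\Phi_m(\tau)$ satisfying (3.1), and a periodic orbit $x^*$ with symbol sequence $(*L_1*L_2)^\infty$, both holomorphic in $|\tau|<1$, with the following properties. At regular times $x_n^*\approx\hat x_n$. The values $z_1,z_2$ at the markers preceding $L_1,L_2$ satisfy $z_1\approx z_2\asymp\varepsilon$. The pivots there, formed with $s=2x^*$ out to the neighboring markers, are $\tau_1r_1$ and $\tau_2r_2$.*

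**Proof.** Let $z,z',a-2,b$ be $O(\sqrt\varepsilon)$. On each of the three words we solve (1.1) with boundary values $z,z'$. At the model, a product of $k$ consecutive factors $|2\hat x_n|$ is at least $2^k/P$, so the linearized equations have an inverse of norm at most $P$ in the supremum norm. The contraction principle gives a solution within $P\sqrt\varepsilon$ of the model, holomorphic in the data.

By (3.3), which also holds for the model, the first point of this solution is $g(z)+Y$ with $Y\approx Y_i$. The last point of $L_1$ or $L_2$ is $-\sqrt{a+z'+bx}$, where $x\approx\sqrt{2-\sqrt2}$ or $x\approx-\sqrt{2-\sqrt2}$, respectively.

Let $z_1,z_2=O(\varepsilon)$ and $z_3\asymp\sqrt\varepsilon$ be the values at the three junctions, and let $b\asymp\varepsilon$, $\mu=O(\varepsilon^2)$. For $z=O(\varepsilon)$ put
$$H(z)=z^2-a-g(z)+b\sqrt{a+z}=z^2+c_1bz+c_2b^2-\mu+O(\varepsilon^3),$$
where $c_1=\frac14+\frac1{2\sqrt2}$ and $c_2$ is a constant. Equation (1.1) at the junctions and the two conditions on the pivots read
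$$\begin{aligned}
H(z_1)-Y_1-\alpha b^2/2&=O(\varepsilon^{2+c}),&\qquad 2z_1+c_1b&=O(\varepsilon^{1+c}),\\
H(z_2)-Y_2+\alpha b^2/2&=O(\varepsilon^{2+c}),& 2z_2+c_1b&=O(\varepsilon^{1+c}),\\
z_3^2-Y_3-2\sqrt2\,b&=O(\varepsilon^{1+c}).
\end{aligned}$$
The error terms are holomorphic. Take as unknowns $\mu/\varepsilon^2$, $b/\varepsilon$, $z_1/\varepsilon$, $z_2/\varepsilon$ and $z_3/\hat z$. Without the errors, the system has a uniformly nondegenerate solution: we find successively $z_1=z_2=-c_1b/2$, then $b\approx i\varepsilon$ from $\alpha b^2=Y_2-Y_1$, and then $\mu$ and $z_3\approx\hat z$. The implicit function theorem gives the solution of the full system, and Lemma 3.2 identifies its symbols. $\square$

From now on $(a,b)=\Phi_m(\tau)$. Let $x\in K$ have a marker at time $0$. The marker has *type 1* if the symbol at time $-2$ is $-$, and *type 2* if it is $+$. If the type is $i$, we shift $x^*$ so that $x_0^*=z_i$, and put
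$$\xi=x-x^*,\qquad s=x+x^*,\qquad u=\xi_0.$$
Let $j$ be the first positive time at which the symbols of $x$ and $x^*$ differ, or $N_i$ if that is smaller. Let $k$ be the least positive integer for which the symbols at $-k$ differ, cut off at $2m$ for type 1 and at $N_1$ for type 2. Thus $j>3m/4$ and $k\ge3$. We define the *future and past offsets*
$$y=\xi_j/D(0,j),\qquad \delta=b^k\xi_{-k}/D(-k,0).$$
If $j<N_i$, then $|\xi_j|\ge c|x_j^*|\ge c\sqrt\varepsilon$. By Lemma 3.1, $x_{-n}\approx x^*_{-n}$ for $0<n<k$, so that $|s_{-n}|>1$ and $\delta=O(\varepsilon^3)$. It also follows that
$$\xi_{-k}\approx-2x^*_{-k}\qquad\text{if $k$ is below the cutoff.}\tag{4.3}$$

**Lemma 4.3.** *Let $\sigma=|u|+|y|^{1/2}+|\delta|^{1/2}+|r_i|$. Then*
$$u(u+\tau_ir_i)=y+\delta+O(\varepsilon^c\sigma^2).$$
*Suppose that $x'$ has the same symbols as $x$. Then the pivot for $x+x'$, formed out to the neighboring markers (or sufficiently far, where there is none), is*
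$$u+u'+\tau_ir_i+O(\varepsilon^c(\sigma+\sigma')).$$

**Proof.** We compare the pivots for $x+x^*$ and $x+x'$ with the pivot $\tau_ir_i$ for $2x^*$, using (1.5). The products required there are bounded below. In the past the factors exceed 1. In the future, the initial run of plus signs outweighs the factor $\varepsilon^{3/4}$ in Lemma 3.2(4). By (1.3),
$$\xi_n=O\big((C\varepsilon)^n|u|+C^n|y|\big),\qquad \xi_{-n}=O\big(|u|+(C\varepsilon)^{k-n}\big).$$
So the terms in (1.5) which come from $x$ total
$$O\big(\varepsilon|u|+\varepsilon|y|+(C\varepsilon)^{j-1}+(C\varepsilon)^{k-1}\big).$$
This is $O(\varepsilon^c\sigma)$. If $j\ge N_1$ or $k\ge N_1$, the corresponding term is negligible compared with $r_i$, by (4.2). For $j<N_1$ we use $|y|\ge c^j\sqrt\varepsilon$, and for $3\le k<N_1$ we use $|\delta|\ge(c\varepsilon)^k$.

The same estimate for $x'$ gives the second assertion. The pivot for $x+x^*$ is $u+\tau_ir_i+O(\varepsilon^c\sigma)$, and (1.4) gives the first. $\square$

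**Proposition 4.4.** *In suitable local coordinates, $f^{N_1+N_2}$ is given by maps $F^m_\tau$ which are holomorphic on $\Delta\times\{|\tau|<1\}$ and converge uniformly to $F_{\rho,\tau}$.*

**Proof.** At four consecutive markers of $x^*$, prescribe the values
$$z_2+r_2Z,\quad z_1+r_1X,\quad z_2+r_2W,\quad z_1+r_1X^+,$$
with $Z,X,W,X^+$ bounded. Solve (1.1) on the intervening words $L_2,L_1,L_2$ as in Proposition 4.2. The resulting values are $\approx x_n^*$, so the calculation of Lemma 4.3 applies to the two middle markers. Equation (1.1) at these markers becomes
$$X(X+\tau_1)=W+O(\varepsilon^c),\qquad W(W+\tau_2)=X^+-\rho_mX+O(\varepsilon^c).$$
We solve for $W$ and $X^+$ and set $F^m_\tau(Z,X)=(W,X^+)$. The map $(Z,X)\mapsto(x_{-1},x_0)$ is locally biholomorphic, since $\partial x_{-1}/\partial Z\ne0$ by (1.3). It intertwines $F^m_\tau$ and $f^{N_1+N_2}$. $\square$

## §5. Absence of Tangencies

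The equation in Lemma 4.3 degenerates when the two offsets cancel. We now show that, for a suitable $\tau$, their arguments prevent this.

A marker of type 1 which is followed by $L_1*$ forms a *double block* together with the next marker, which has type 2. Each remaining marker forms a *single block*. We also use the following terms.

- A marker of type $i$ is *free* if it is not followed by $L_i*$.
- A marker of type 2 is *linked* if it is followed by $L_2*$. A block is linked if its last marker is.
- A marker of type 2 is *signed* if it is followed by $L_1*$. Such a marker is free.

For a marker of type 2 we write $v=\Lambda_2y$. If it is linked, then by Lemma 3.2(3) the next marker has $u\approx v$. Let
$$\Theta=[-\pi/4,0]\cup[3\pi/4,5\pi/4].$$

**Lemma 5.1.** *Consider a free marker.*

1. *In type 1, $y$ is nearly real and $|y|\ge\varepsilon^{13/4}/P$.*
2. *In type 2, $|v|\ge\varepsilon^2$, and $\arg y$ is within $O(\varepsilon^c)$ of $\Theta$. If $|y|\le\varepsilon^{11/4}$, then $v$ is nearly real.*
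3. *If the marker is signed, then $u^2\approx y\approx|y|\asymp\varepsilon^2$.*
4. *If $x'$ has the same symbols as $x$, then $y'\approx y$. If the next marker is at time $N$, and $D'$ is formed with $x+x'$, then $\varepsilon^{3/4}/|D'(0,N)|\le\varepsilon^c|y|$.*

**Proof.** Call the time $\ell$ in type 2 exceptional. At other times $0<n<j$ we have $|s_n|\ge cm^{-4}$, so $s_n$ is nearly real. Likewise $\xi_j$ is nearly real unless $j$ is exceptional. When $j=N_i$, this holds because $x_j$ is regular and preceded by $-$, while $x^*_j=O(\varepsilon)$. In all cases $|\xi_j|\ge c\varepsilon^{3/4}$.

Let $j_1=j-\lceil8\log_2m\rceil$. By Lemma 3.1, $x_n=x_n^*(1+O(m^{-4}))$ for nonexceptional $0<n<j_1$. At an exceptional time $\ell\le j$ we have $c|x^*_\ell|\le|x_\ell|\le C\varepsilon^{-1/2}|x^*_\ell|$. Therefore
$$|D(0,j)|\le P\prod_{0<n<j_1}|2x_n|.\tag{5.1}$$
By Lemma 3.2(4) applied to $x^*$, this is at most $P|\Lambda_1|$ in type 1, and at most $P\varepsilon^{-1/2}|\Lambda_2|$ in type 2. This proves 1 and the lower bound in 2.

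In type 2, $D(0,\ell)$ is nearly real and negative. Up to $O(\varepsilon^c)$, Lemma 3.2(2) gives the following.

- If $j<\ell$, then $y$ is real.
- If $j=\ell$, then $\arg\xi_\ell\in[0,\pi/4]$, so $\arg y\in[\pi,5\pi/4]$.
- If $j>\ell$, then $ys_\ell$ is real and $\arg(-s_\ell)\in[0,\pi/4]$.

In each case $\arg y\in\Theta$. If $j\le\ell$, then $|y|\ge c\sqrt\varepsilon\,4^{-m}\ge c\varepsilon^{5/2}$. If $j>\ell$, then (1.3) gives
$$\xi_\ell=D(0,\ell)\,y+O((C\varepsilon)^\ell),\qquad D(0,\ell)\asymp\varepsilon^{-2}.$$
Thus $|y|\le\varepsilon^{11/4}$ implies $s_\ell\approx2\hat z$, and $v$ is nearly real. For a signed marker $j>\ell$ and $\xi_\ell\approx-1$. This gives 3, by Lemma 4.3 and the bound $\delta=O(\varepsilon^3)$.

The relation $y'\approx y$ follows from Lemma 3.2(3). By (5.1) and Lemma 3.2(4),
$$|y\,D'(0,N)|\ge|\xi_j|\,(3/2)^{N-j}/P.$$
Either $|\xi_j|\ge c\sqrt\varepsilon$, or $j$ is a regular passage with $|x_j|\le\sqrt\varepsilon$. In the latter case $N-j\ge m/2-C$. Both cases give 4. $\square$

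At each signed marker we replace $*$ by the sign of $\mathrm{Re}\,u$. We call the resulting sequence the *reduced code*. Its entries are locally constant on $K$, and it determines the symbols by Lemma 3.3.

A marker of type 1, and the block it begins, will be called *principal* if $k\ge m+6$. The marker after a linked one is principal.

**Lemma 5.2.** *Consider the first marker of a block.*

1. *If it is principal, then $\delta=O(\varepsilon^{2/3}r_1^2)$.*
2. *If it has type 1 and is not principal, then $\delta\approx\pm i^k|\delta|$ and $\delta\asymp(\varepsilon/2)^k$. In particular $|\delta|\ge c\varepsilon^{-1/3}|r_1|^2$.*
3. *If it has type 2, then $|\delta|\ge c\varepsilon|\gamma|$, and $\arg\delta$ is within $O(\varepsilon^c)$ of $\frac\pi4\mathbf Z$.*

*In cases 2 and 3, $\delta'\approx\delta$ for any $x'$ with the same reduced code.*

**Proof.** If $k$ is below the cutoff, (4.3) gives
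$$\delta\approx-2\hat x_{-k}(i\varepsilon)^k\Big/\prod_{0<n<k}2\hat x_{-n}.$$
In type 1 the points $\hat x_{-n}$ approach $-1$ geometrically, so $\delta\asymp(\varepsilon/2)^k$. At the cutoff, $\delta=O(\varepsilon^{2m})$. Now $(\varepsilon/2)^{m+5}\asymp\varepsilon^{m+6}$, and 1 and 2 follow from (4.2).

The formula also gives 3, except when $k=N_1$. In that case $\delta\approx\gamma\xi_{-k}$, and $-k$ is a passage with $Y\asymp\varepsilon^2$. If this passage is regular, then $\xi_{-k}^2\approx2\sqrt2\,b$ by (3.2). If it is a marker, it is signed, since our block is single. Then $\xi_{-k}$ is nearly real and $\asymp\varepsilon$, by Lemma 5.1(3) and $z_1\approx z_2$. In both cases the reduced code determines $\xi_{-k}$ up to $\approx$. $\square$

The next lemma is the reason for our choice of $\varphi$.

**Lemma 5.3.** *Let a marker of type 2 satisfy $|y|\le\varepsilon^{11/4}$ and $|v|\ge\varepsilon^{-1/10}|r_1|$. Then $\arg v$ is not within $m^{-2}$ of $\varphi+\pi\mathbf Z$. If in addition $|v|\notin[\varepsilon^{1.95},\varepsilon^{1.55}]$, then $\arg v$ is not within $m^{-2}$ of $\varphi+\frac\pi4\mathbf Z$.*

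**Proof.** Consider first any linked marker with $|v|\ge\varepsilon^{-1/10}|r_1|$. The next marker is principal, and by Lemma 4.3 its future offset is $\approx v^2$. If $v^2$ is not nearly real, then this marker is not free, so it begins a double block. At the second marker of that block, Lemma 4.3 gives
$$u_1\approx\Lambda_1v^2,\qquad y_1\approx\Lambda_1^2v^4,\qquad v_1/r_1\approx(v/r_1)^4.\tag{5.2}$$
Recall that $\Lambda_1$ is real and $\arg\Lambda_2\equiv\varphi+O(m^{-4})$ modulo $\pi$.

Put $\beta_n=(4^{n+1}-1)\varphi/3$, so that $\beta_0=\varphi$ and $\beta_{n+1}=4\beta_n+\varphi$. If $n+1<\nu$, then $4\varphi\le4\beta_n<\pi/3$. Otherwise
$$\beta_n\equiv\frac{\pi-\varphi}3\pmod\pi,\qquad 4\beta_n\equiv\frac{4(\pi-\varphi)}3\pmod{2\pi}.$$
Thus $\beta_n$ stays a fixed distance from $\frac\pi2\mathbf Z$, and $4\beta_n$ stays a fixed distance from $\Theta$.

Suppose that $\arg v$ is within $m^{-2}$ of $\varphi+\pi\mathbf Z$. By Lemma 5.1(2) the marker is linked. We apply (5.2) repeatedly and get markers with
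$$\arg v_n\equiv\beta_n+O(4^nm^{-2})\pmod\pi.$$
As long as the error is small, $\arg y_{n+1}$ stays away from $\Theta$, so the new marker is again linked and the induction continues. But linked markers have $|v_n|\le1$, while $|v_n/r_1|\ge\varepsilon^{-4^n/11}$. By (4.2) these inequalities conflict once $4^n\ge Cm$, and at that stage the error is only $O(1/m)$. This proves the first assertion.

If the second assertion fails, neither $v$ nor $v^2$ is nearly real, so (5.2) again applies. Since $|u_1|\le C\varepsilon^{3/4}$, we have $|v|\le C\varepsilon^{13/8}$, and hence $|v|<\varepsilon^{1.95}$. Then $|y_1|\le C\varepsilon^{2.8}$ and $\arg v_1\equiv\beta_1+O(m^{-2})$ modulo $\pi$. So this marker is linked, and the same induction starts from $n=1$. $\square$

For a double block, let $u,w$ be the values of $x-x^*$ at its two markers. Let $\delta$ be the past offset of the first, and $y$ the future offset of the second. Put
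$$X=u/r_1,\qquad W=w/r_2,\qquad T=\delta/r_1^2,\qquad X^+=y/r_2^2=v/r_1.$$
Lemma 4.3 gives
$$\begin{aligned}X(X+\tau_1)&=W+T+O\big(\varepsilon^c(1+|X|^2+|W|+|T|)\big),\\ W(W+\tau_2)&=X^+-\rho_mX+O\big(\varepsilon^c(1+|W|^2+|X|+|X^+|)\big).\end{aligned}\tag{5.3}$$
In particular, with $Q=Q_{\rho_m,\tau}$, a principal double block satisfies
$$X^+=Q(X)+O(\varepsilon^c(1+|X|^4)).\tag{5.4}$$

**Lemma 5.4.** *After passing to a subsequence, we can choose $\tau=\tau(m)\to\tau_\infty$, in any given neighborhood of $0$, with the following properties. The critical points of $Q_{\rho,\tau_\infty}$ are simple and escape. No principal double block has $X$ within $m^{-3}$ of a critical point of $Q$.*

**Proof.** For parameters near $(\rho,0)$, the critical points $e_1,e_2,e_3$ are simple and escape. By Böttcher's theorem, $Q^n(e_i)=(1+o(1))\exp(4^nG_i)$ as $n\to\infty$, where $G_i$ is holomorphic in the parameters and $\mathrm{Re}\,G_i>0$.

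For fixed $\rho$, the function $G_i$ is not constant in $\tau$. Indeed, the pairs $(\tau,X)$ with $X$ critical form the connected surface
$$(2X+\tau_1)(2X(X+\tau_1)+\tau_2)=-\rho.$$
The escape rate of $X$ is continuous on this surface, pluriharmonic where positive, and zero where $X=0$. So it is nowhere locally equal to a positive constant.

Let $R=-\log|r_1|\asymp m^2$, and pass to a subsequence on which $\log_4R$ converges modulo 1. Choose a small ball of values of $\tau$ on which $dG_i\ne0$ and $\log_4\mathrm{Re}\,G_i$ stays away from this limit modulo 1. There are then integers $n_i$ such that on the ball
$$(1+c)R\le4^{n_i}\mathrm{Re}\,G_i\le(4-c)R.$$
As $m\to\infty$, the arguments of $r_1Q^{n_i}(e_i)$ become uniformly distributed over the ball. For each $i$, the proportion on which this argument is within $1/10$ of $\pi\mathbf Z$ tends to $1/(5\pi)$. Choose $\tau(m)$ outside these three sets, and pass to a convergent subsequence.

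By Lemma 5.1, a principal double block with $|v|\le\varepsilon^3$ is linked, and the next block is again principal and double. Suppose that $|X-e_i|\le m^{-3}$. By (5.4), the successive values of $X^+$ follow the critical orbit. Once that orbit is large, the relative error at step $n\le n_i$ is $O(4^nm^{-3})=O(1/m)$. For $n<n_i$ we have $|v|\le e^{-cR}\le\varepsilon^3$, so the sequence of blocks continues.

At step $n_i$ we have $|v|>1$, so the marker is free. Also $|y|=|\Lambda_1^2r_1^4X^+|\le\varepsilon^3$. By Lemma 5.1(2), $v$ is nearly real. This contradicts the choice of $\tau$. $\square$

We fix this value of $\tau$. The *equations of a block* are
$$u(u+\tau_ir_i)=y+\delta$$
for a single block, and
$$u(u+\tau_1r_1)=w/\Lambda_1+\delta,\qquad w(w+\tau_2r_2)=y+\gamma u$$
for a double block. We regard $y$ and $\delta$ as data. To each marker of type $i$ we attach the *scale* $S=|x_0-z_i|+|r_i|$. We normalize by dividing each unknown by its scale, and each equation by the square of that scale. Let $M$ be the Jacobian matrix of the normalized equations at the actual values of the unknowns.

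**Theorem 5.5.** *At every marker, $|y|+|\delta|\le PS^2$. For every block, the actual values satisfy the normalized equations up to $O(\varepsilon^c)$, and $\|M\|,\|M^{-1}\|\le P$. For a principal double block with $X$ outside a fixed neighborhood of the critical points, $P$ may be replaced by $C$.*

**Proof.** The assertion about the equations follows from the first assertion and Lemma 4.3.

For a single block, $|y|+|\delta|\ge\varepsilon^{-c}|r_i|^2$ by Lemmas 5.1(1) and 5.2(3). It therefore suffices to show that $|y+\delta|\ge(|y|+|\delta|)/P$, for then $u^2\approx y+\delta$ and $|M|\approx2$.

In type 1, $y$ is nearly real and $|y|\ge\varepsilon^{13/4}/P$. The offset $\delta$ is either nearly imaginary ($k=3$) or $O(\varepsilon^4)$, so there is no cancellation. In type 2, suppose that $|y+\delta|\le m^{-3}|\delta|$. Then $|y|\le C\varepsilon^3$, $|v|\ge c\varepsilon$, and $\arg v$ is within $O(m^{-3})$ of $\varphi+\frac\pi4\mathbf Z$. This contradicts Lemma 5.3.

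For a double block,
$$|\det M|=\frac{|(2X+\tau_1)(2W+\tau_2)+\rho_m|}{(1+|X|)(1+|W|)}.$$
If the block is principal, then $1+|W|\asymp(1+|X|)^2$. The offsets are $O(S^2)$, the entries of $M$ are bounded, and the numerator is $|Q'(X)|+O(\varepsilon^c(1+|X|)^3)$. The result follows from Lemma 5.4.

If the block is not principal, then $|T|\ge c\varepsilon^{-1/3}$. We claim that
$$|X|^2>m^{-3}|T|,\qquad |W|^2>m^{-3}|X|.\tag{5.5}$$
If the first inequality fails, (5.3) gives $w=-\Lambda_1\delta(1+O(m^{-3}))$ and $y=\Lambda_1^2\delta^2(1+O(m^{-3}))$. Since $|w|\le C\varepsilon^{3/4}$, we must have $k\ge4$, so $|y|\le C\varepsilon^3$. Also $v/r_1\asymp T^2$, and $\arg v\equiv\varphi+O(m^{-3})$ modulo $\pi$. This contradicts Lemma 5.3.

If the second inequality fails, then $u^2\approx\delta$ and $v=\rho_mu(1+O(m^{-3}))$. Thus $\arg v$ is within $O(m^{-3})$ of $\varphi+\frac\pi4\mathbf Z$, and $|v/r_1|\ge c\varepsilon^{-1/6}$. Moreover $y=O(\gamma)$, and either $v\asymp\varepsilon^{3/2}$ or $v=O(\varepsilon^2)$. This again contradicts Lemma 5.3.

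Now (5.3) and (5.5) bound the offsets and the entries of $M$. They also show that $|X|,|W|\ge\varepsilon^{-c}$, so $|\det M|\approx4$. $\square$

## §6. Coding and Hyperbolicity

It remains to replace the stars of the reduced code by signs in such a way that Proposition 1.1 applies.

A *run* is a sequence of consecutive blocks, each linked to the next. The *depth* of a block is the number of consecutive linked blocks starting with it. It may be $0$ or $\infty$. In a run, every linked block other than the first is principal and double, and the values of $X$ form a pseudo-orbit of $Q$ in the sense of (5.4).

All critical points of $Q_{\rho,\tau_\infty}$ escape. So its Julia set is hyperbolic and is conjugate to the one-sided 4-shift (see [BDK]). Take small disjoint neighborhoods $\Omega_1,\dots,\Omega_4$ of the four cylinders, with union $\Omega$. For large $m$, the polynomial $Q$ is injective near each $\overline\Omega_i$ and uniformly expands a fixed conformal metric on $\Omega$. The points of its Julia set are determined by their itineraries.

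A pseudo-orbit which leaves $\Omega$ becomes large in a bounded number of steps, and then grows doubly exponentially. Since $|X|\le|r_1|^{-1}=e^{O(m^2)}$, we obtain two facts.

- There is $d_0=O(\log m)$ such that every principal double block of depth at least $d_0$ has $X\in\Omega$.
- In any run, Theorem 5.5 holds with $C$ in place of $P$ for all but a bounded number of blocks.

We call a principal double block of depth greater than $d_0$ *deep*. At a deep block we use the two stars to record the index $i$ with $X\in\Omega_i$.

For the other blocks we first choose approximate data $\bar\delta,\bar y$. By Lemmas 5.1(4) and 5.2 and the compactness of $K$, we can choose $\bar\delta\approx\delta$, and at depth 0 also $\bar y\approx y$, depending only on a bounded portion of the reduced code around the block. For principal blocks we take $\bar\delta=0$ instead.

By Theorem 5.5 and the contraction principle, the equations with data $\bar\delta,\bar y$ at a block of depth 0 have a solution within normalized distance $O(\varepsilon^c)$ of the actual values. It is the only solution within distance $1/P$. We call it the *chosen solution*.

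For depths $1,\dots,d_0$ we proceed inductively, taking $\bar y=\bar u/\Lambda_2$, where $\bar u$ is the first coordinate of the chosen solution of the next block. If $e$ and $e^+$ are the normalized errors for the block and its successor, then
$$e\le P(\varepsilon^c+e^+).$$
Here $P$ may be replaced by $C$, with boundedly many exceptions in the run. Since $C^{d_0}\le P$, all these errors are $O(\varepsilon^c)$, and the induction is justified.

Finally, if the depth exceeds $d_0$ but the block is not deep, we take $\bar y=0$. This is permissible because the next block has $X\in\Omega$, so that at the last marker $|y|\le C|r_2|^2\le\varepsilon^cS^2$.

The equations of a single block have at most two solutions, and those of a double block at most four. Order them lexicographically, and use the stars of the block to record the index of the chosen solution. If the last marker is signed, we count only the solutions which have the prescribed sign there. There are then at most one or two, respectively. To see this for a double block, note that $\gamma u$ is negligible compared with $\bar y\asymp\varepsilon^2$ at all solutions, and let $\gamma$ tend to zero.

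Each chosen solution is locally constant on $K$. We have thus defined a continuous map $h:K\to\{+,-\}^{\mathbf Z}$ which commutes with the shift.

**Lemma 6.1.** *If $h(x)=h(x')$, then $x$ and $x'$ have the same reduced code, and $|x_n-x'_n|\le\varepsilon^cS$ at every marker.*

**Proof.** The first assertion follows from Lemma 3.3. By induction on the depth, the chosen solutions for $x$ and $x'$ coincide. This proves the estimate at blocks which are not deep.

A sequence of deep blocks gives two $O(\varepsilon^c)$-pseudo-orbits of $Q$ in $\Omega$ with the same itinerary. If they continue forever, they are shadowed by the same orbit in the Julia set. Otherwise they arrive at a block of depth $d_0$, where they are $O(\varepsilon^c)$-close. We then pull back by the contracting inverses of the maps $Q|\Omega_i$. In either case $X-X'=O(\varepsilon^c)$, and (5.3) gives the same bound for $W-W'$. $\square$

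**Theorem 6.2.** *For large $m$ in our subsequence, the map with parameter $\Phi_m(\tau(m))$ is a horseshoe.*

**Proof.** Let $h(x)=h(x')$, and let $\xi$ now denote a bounded solution of (1.2). At markers put $\zeta=\xi/S$, and let $\|\zeta\|$ be the supremum of $|\zeta|$, which is finite. We will show that $\|\zeta\|\le\varepsilon^c\|\zeta\|$.

Apply (1.4) at each marker, out to the neighboring markers. Where there is no neighboring marker, the corresponding term tends to zero by Lemma 3.2(4). By Lemmas 4.3 and 6.1 and Theorem 5.5, the normalized equations for a block have matrix $M+O(\varepsilon^c)$. Their right-hand sides contain a term $A^-\zeta^-$ from the preceding marker and a term $A^+\zeta^+$ from the following one. With $S^\pm$ the scales of these markers and $N^\pm$ their distances from the block,
$$|A^-|=\frac{|b|^{N^-}S^-}{|D'(-N^-,0)|\,S^2},\qquad |A^+|=\frac{S^+}{|D'(0,N^+)|\,S^2}.$$
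In the first formula, time $0$ and $S$ refer to the first marker of the block, and in the second formula to the last. Note that $S^\pm\le C\varepsilon^{3/4}$.

If the block is not linked, then $|A^+|\le\varepsilon^c$ by Lemma 5.1(4). If it is linked, then $|A^+|\approx(|y|+|r_2|^2)/S^2$, which is bounded by Theorem 5.5.

To estimate $A^-$, suppose first that $N^->k$. If $k=2m$, then $|A^-|\le\varepsilon^c$ by (4.2). Otherwise $|x_{-k}-x^*_{-k}|\ge c\sqrt\varepsilon$ and $|D'(-N^-,0)|\ge c\varepsilon^{3/4}|D(-k,0)|$. Hence
$$|A^-|\le C\sqrt\varepsilon\,|\delta|/S^2\le\varepsilon^c.$$
The case $N^-=k$ occurs only for a single block preceded by a signed marker. Here $|A^-|\approx|\delta|/S^2\le P$, and this is $O(\varepsilon)$ if the block is itself signed. Thus any block which ends in a signed marker has $|A^\pm|\le\varepsilon^c$, and so $|\zeta|\le\varepsilon^c\|\zeta\|$ on it. It follows that for every block
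$$|A^-\zeta^-|\le\varepsilon^c\|\zeta\|.$$

We conclude that $|\zeta|\le\varepsilon^c\|\zeta\|$ on blocks of depth 0, and that $|\zeta|\le\varepsilon^c\|\zeta\|+P|\zeta^+|$ on linked blocks. As before, $P$ may be replaced by $C$ with boundedly many exceptions in a run. So $|\zeta|\le\varepsilon^c\|\zeta\|$ at all depths up to $d_0$.

At a deep block, eliminating the second unknown gives
$$\xi^+=(Q'(X)+O(\varepsilon^c))\,\xi+O(\varepsilon^c|r_1|\,\|\zeta\|),$$
where $\xi,\xi^+$ are the values at the first markers of the block and its successor. Since $Q$ is expanding on $\Omega$, we may solve backward, from depth $d_0$ or from infinity, and sum a geometric series. This gives $|\zeta|\le\varepsilon^c\|\zeta\|$ at deep blocks. One further step gives the same bound at the remaining blocks.

Thus $\xi$ vanishes at all markers. By (1.3) and Lemma 3.2(4) it vanishes everywhere, and this also covers orbits without markers. Proposition 1.1 now applies. $\square$

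**Proof of Theorems 1 and 2.** Apply Proposition 2.2 to the maps of Proposition 4.4, and put $V_m=\Phi_m(U_m)$. The value of $\tau$ is determined by $(a,b)$ and the orbit $x^*$, and a Hénon map has only finitely many points of each period. So $\Phi_m$ is a holomorphic map with finite fibers between domains of $\mathbf C^2$, and is therefore open. Consequently $V_m$ is open and $\partial V_m\subset\Phi_m(\partial U_m)$.

Assertion 1 of Theorem 2 follows from (3.1), and assertion 2 from Proposition 2.2. In Lemma 5.4 we choose $\tau(m)$ in the fixed neighborhood of $0$ which is contained in $U_m$. Assertion 3 is then Theorem 6.2.

Since $\partial V_m$ does not meet $\mathcal H$, the nonempty set $\mathcal H\cap V_m$ is a union of components of $\mathcal H$. By assertion 1, for large $m$ the sets $V_m$ are pairwise disjoint and relatively compact in $\mathbf C\times\mathbf C^*$, and they converge to $(2,0)$. This proves Theorem 1. $\square$
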